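\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,fullpage,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{List-edge coloring multigraphs with small additive error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Iliopoulos and Sinclair made a theorem of Kahn constructive by coloring the edges of any multigraph, in polynomial time, from lists of size $(1+o(1))\chi_e^*$, where $\chi_e^*$ is the fractional chromatic index. We give a polynomial time algorithm whose additive error is $O(\min\{(\chi_e^*)^{12/13},\sqrt{\chi_e^*\log m}\})$ on multigraphs with $m$ edges. We then prove, non-constructively, that lists of size $\Delta+O(\mu)$ always suffice, where $\Delta$ is the maximum degree and $\mu$ the maximum multiplicity. In particular, the List Coloring Conjecture holds for simple graphs up to an absolute additive constant.
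\end{abstract}

\section{Introduction}

An edge coloring of a loopless multigraph $G=(V,E)$ gives different colors to any two edges that share an endpoint. The least number of colors needed is the \emph{chromatic index} $\chi_e(G)$. In \emph{list-edge coloring}, each edge $e$ must take its color from its own list $L_e$. The \emph{list chromatic index} $\chi_e^\ell(G)$ is the least $q$ such that this can be done whenever all lists have size $q$. The List Coloring Conjecture predicts that $\chi_e^\ell(G)=\chi_e(G)$. Our subject is how many extra colors suffice, both for a coloring to exist and for one to be found efficiently.

Write $\Delta=\Delta(G)$ for the maximum degree and $\mu=\mu(G)$ for the maximum number of parallel edges. The \emph{fractional chromatic index} $\chi_e^*=\chi_e^*(G)$ is the least total weight of a nonnegative combination of matchings that covers every edge once. It satisfies $\Delta\le\chi_e^*\le\chi_e\le\Delta+\mu$, where the last inequality is Vizing's theorem~\cite{Vizing}. Kahn~\cite{Kahn00} proved that $\chi_e^\ell\le(1+o(1))\chi_e^*$ as $\chi_e^*\to\infty$, and Iliopoulos and Sinclair turned his proof into an algorithm.

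\begin{theorem}[\cite{IS}]\label{thm:IS}
Lists of size $(1+o(1))\chi_e^*(G)$ allow a list-edge coloring of any multigraph $G$ to be found in expected polynomial time.
\end{theorem}

Our first result replaces the $o(1)$ term by a power saving.

\begin{theorem}\label{thm:alg}
There are an absolute constant $C$ and a randomized algorithm with the following property. Given a multigraph with $m\ge2$ edges and lists of size at least
\[
\chi_e^*+C\min\Bigl\{(\chi_e^*)^{12/13},\ \sqrt{\chi_e^*\log m}\Bigr\},
\]
the algorithm finds a list-edge coloring in expected polynomial time.
\end{theorem}

Our second and main result is the list version of Vizing's theorem, up to the constant in front of $\mu$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that $\chi_e^\ell(G)\le\Delta(G)+C\mu(G)$ for every multigraph $G$. In particular, every simple graph satisfies $\chi_e^\ell(G)\le\Delta(G)+C$.
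\end{theorem}

For general multigraphs we know of no earlier power saving in Kahn's theorem, even without an algorithm. For simple graphs, Kahn~\cite{Kahn96} obtained $\Delta+o(\Delta)$. H\"aggkvist and Janssen~\cite{HJ} reduced the error to $O(\Delta^{2/3}\sqrt{\log\Delta})$, Molloy and Reed~\cite{MR} reduced it to $O(\sqrt\Delta\log^4\Delta)$, and Molloy~\cite{Molloy} has announced $\Delta^{2/5}\,\mathrm{polylog}\,\Delta$. The conjecture itself is known for special classes, among them bipartite multigraphs~\cite{Galvin} and several families of complete graphs~\cite{HJ,Jafari}.

The order of the error term in Theorem~\ref{thm:main} is optimal, since a triangle with all multiplicities $\mu$ needs $\Delta+\mu$ colors. The theorem does not settle the List Coloring Conjecture. Its constant is large, and when $\mu\ge\Delta^{12/13}$ it adds nothing to Theorem~\ref{thm:alg}. Its proof uses the Combinatorial Nullstellensatz and does not give an efficient algorithm.

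\subsection{Technical Overview}

The proof of Theorem~\ref{thm:alg} uses no hard-core distributions. For the first bound, each color is reserved on a random matching of those vertex pairs that are joined by many edges. The matching is generated locally by merging color classes along short alternating paths, a form of the dependent rounding of Chekuri, Vondr\'ak and Zenklusen~\cite{CVZ}. The remaining edges have small multiplicity, and we color them by the semi-random method, following~\cite{Kahn96,RS}. For the second bound, we process one color at a time and maintain a martingale in the matching polytope. Martingale edge weights also appear in online edge coloring~\cite{BSVW}.

Theorem~\ref{thm:main} starts from the Alon--Tarsi method~\cite{AT}. This shows that a $d$-regular multigraph has list chromatic index $d$ if a signed count of its $d$-edge colorings is nonzero~\cite{EG}. By a congruence of Glynn~\cite{Glynn}, recently applied to complete graphs by Jafari~\cite{Jafari}, the count is nonzero when the multigraph is bipartite and $d+1$ is prime. We show that such certificates can be added over the pieces of a decomposition, at a cost of $O(1)$ colors per piece. Moreover, arbitrarily many pieces cost only $O(1)$ colors in total if they are separated by the value of $y_u+y_v$ modulo $1$, for some vertex weights $y$. This device is modeled on the cyclic ordering used for complete graphs in~\cite{HJ}.

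It remains to split $G$ into boundedly many such families of almost exactly regular bipartite pieces. We obtain the pieces from a random labeling of the vertices, and correct their degrees by flows. Sparse cuts may obstruct these flows. We remove the obstructions by a local search that changes a few labels.

\subsection{Organization of the Paper}

Section~\ref{sec:background} lists the tools we use, and Section~\ref{sec:alg} proves Theorem~\ref{thm:alg}. Section~\ref{sec:poly} contains the algebraic argument. Section~\ref{sec:main} constructs the decomposition and proves Theorem~\ref{thm:main}, with the concentration estimates placed in Appendix~\ref{app}.

\section{Background and Preliminaries}\label{sec:background}

\subsection{The Lov\'asz Local Lemma}

Our events are determined by finitely many independent random variables. We need two forms of the Local Lemma~\cite{EL}.

\begin{theorem}[\cite{MT}]\label{thm:MT}
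Suppose each bad event has probability at most $p$ and shares variables with at most $d$ bad events, itself included, where $d\ge2$ and $\mathrm{e}pd\le1$. Repeatedly resample the variables of a bad event that occurs. The expected number of resamplings until none occurs is at most the number of bad events.
\end{theorem}

\begin{lemma}\label{lem:LLL}
Let $D\ge4$ and $c\ge1$. Suppose each bad event has an integer \emph{size} $s\ge1$, depends on at most $sD^c$ variables, and has probability at most $D^{-(2c+2)s}$. If each variable affects at most $D^{cs}$ events of size $s$, for every $s$, then all bad events can be avoided.
\end{lemma}

\begin{proof}
Use the weights $x=D^{-(2c+1)s}$ in the general Local Lemma. The weights of the events affected by one variable sum to at most $2D^{-c-1}$. Hence the product of $1-x$ over the neighbors of an event of size $s$ is at least $\mathrm{e}^{-4s/D}\ge D^{-s}$.
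\end{proof}

\subsection{Concentration Inequalities}

Besides the usual Chernoff--Hoeffding bounds, we use the following.
\begin{enumerate}[(C1)]
\item A sum $X$ of independent variables in $[0,b]$ satisfies $\Pr(X\ge2\ex X+bs)\le \mathrm{e}^{-s}$ and $\Pr(X\ge bs)\le(\mathrm{e}\,\ex X/(bs))^s$.
\item Let $X$ be a function of independent variables, the $i$-th of which can change it by at most $c_i$. Then $\Pr(|X-\ex X|\ge t)\le2\exp(-2t^2/\sum c_i^2)$. If the variables are Bernoulli with mean $\pi$, this probability is also at most $2\exp(-t^2/(2\pi\sum c_i^2+t\max c_i))$; see~\cite{McD,Warnke}.
\item Martingale differences $X_i$ satisfy $\|\sum X_i\|_p^2\le(p-1)\sum\|X_i\|_p^2$ for $p\ge2$; see~\cite{Rio}.
\item Let $Y_0=0,Y_1,\dots$ be a martingale of symmetric $n\times n$ matrices whose differences $X_i$ satisfy $\|X_i\|\le b$ and $\|\sum_i\ex[X_i^2\mid\text{past}]\|\le\sigma^2$. Then $\Pr(\max_i\|Y_i\|\ge t)\le2n\exp(-t^2/(2\sigma^2+bt))$; see~\cite{Tropp}.
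\end{enumerate}

\subsection{Matchings, Flows and Rounding}\label{sec:tools}

By Edmonds' theorem~\cite{Edmonds}, a vector $y\in\mathbb{R}_{\ge0}^E$ lies in the matching polytope if and only if its sum at each vertex is at most $1$ and its sum inside each odd vertex set $S$ is at most $(|S|-1)/2$. In polynomial time one can test membership, write a member as a convex combination of matchings, and compute $\chi_e^*$; see~\cite{GLS}. An edge coloring with $\chi_e^*+O(\sqrt{\chi_e^*})$ colors can also be found in polynomial time~\cite{SS,Scheide}. Lists of size $2\Delta$ can be handled greedily.

A \emph{flow} is an antisymmetric matrix $\psi$ indexed by $V$, and $\dv\psi(u)=\sum_v\psi_{uv}$. We write $\xi(S)=\sum_{u\in S}\xi_u$. The next lemma is the max-flow min-cut theorem, applied after joining a new vertex to all others with capacity $\epsilon$.

\begin{lemma}\label{lem:flow}
Let $c_{uv}=c_{vu}\ge0$, $\xi\in\mathbb{R}^V$ and $\epsilon\ge0$. If $|\xi(S)|\le\sum_{u\in S,v\notin S}c_{uv}+\epsilon|S|$ for all $S\subseteq V$, then some flow $\psi$ has $|\psi_{uv}|\le c_{uv}$ and $\|\dv\psi-\xi\|_\infty\le\epsilon$.
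\end{lemma}

\begin{theorem}[\cite{BF}]\label{thm:BF}
Suppose each of finitely many real numbers appears in at most $t$ of some given subsums. Then the numbers can be rounded to their floors or ceilings so that each subsum changes by at most $t$.
\end{theorem}

\section{Efficient List-Edge Coloring: Proof of Theorem~\ref{thm:alg}}\label{sec:alg}

A coloring can be verified, so it suffices to succeed in polynomial time with constant probability. We prove the first bound in Sections~\ref{sec:thealg}--\ref{sec:light} and the second in Section~\ref{sec:second}.

Compute an edge coloring of $G$ with $D\le\chi_e^*+O(\sqrt{\chi_e^*})$ colors. We may assume that $D$ is large, as otherwise the greedy algorithm works. Put
\[
\epsilon=D^{-1/13},\qquad \mu_0=\epsilon^{-7/2}=\epsilon^{19/2}D,
\]
and trim the lists to size $\lceil(1+10\epsilon)D\rceil$. Let $\mu_{uv}$ be the number of edges between $u$ and $v$. The pair $uv$ and its edges are \emph{heavy} if $\mu_{uv}>\mu_0$, and \emph{light} otherwise. A vertex is \emph{free} in a matching that does not cover it. The algorithm rests on two lemmas.

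\begin{lemma}\label{lem:matching}
There is a random matching $M$ of heavy pairs, computable in polynomial time from independent variables attached to the vertices, such that:
\begin{enumerate}[(a)]
\item the pair covering $v$, if any, is determined by the variables within distance $O(\epsilon^{-1}\log^3D)$ of $v$;
\item $(1-3\epsilon)\mu_{uv}/D\le\Pr(uv\in M)\le\mu_{uv}/D$ for every heavy pair;
\item each vertex is free with probability at least $\epsilon$, and any two are both free with probability at least $\epsilon^2$;
\item if $a\in\mathbb{R}^V_{\ge0}$ has at most $D$ nonzero entries, then $\sum_{v\text{ free}}a_v$ has variance $O(\|a\|_2^2\log^2D)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:light}
Let $H$ have maximum degree at most $D$ and multiplicity at most $\mu_0$. Suppose its lists have size $\ell\in[\epsilon^2D,D]$, and each color lies in at most $(1-\epsilon)\ell$ of the lists at any vertex. Then $H$ can be list-edge colored in expected polynomial time.
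\end{lemma}

\subsection{The Algorithm}\label{sec:thealg}

\paragraph{The probability space.}
Let $p_{uv}\ge\epsilon^2$ be the probability that $u$ and $v$ are both free in $M$. With probability $0.9$, polynomially many samples of $M$ give us numbers $\kappa_{uv}\in[0,1]$ satisfying $(1-\epsilon)\epsilon^2\le\kappa_{uv}p_{uv}\le\epsilon^2$ for all pairs. Assume that this has happened.

Draw an independent copy $M_c$ of $M$ for each color $c$. For each light edge $e=uv$ and each $c\in L_e$, \emph{mark} $(e,c)$ independently with probability $\kappa_{uv}$. Let $Y_{u,c}$ count the light edges $e=uv$ for which $(e,c)$ is marked and $v$ is free in $M_c$. Put $d=(1+2\epsilon)\epsilon^2D$. An edge $e=uv$ \emph{retains} $c\in L_e$ in the following cases:
\begin{itemize}
\item $e$ is heavy and $uv\in M_c$;
\item $e$ is light, $(e,c)$ is marked, $u$ and $v$ are free in $M_c$, and $Y_{u,c},Y_{v,c}\le d$.
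\end{itemize}

Given $M_c$, the variable $Y=Y_{u,c}$ has variance at most $D$ and mean $\sum_{v\text{ free}}a_v$, where $0\le a_v\le\mu_0$ and $\sum a_v\le D$. By Lemma~\ref{lem:matching}(d),
\[
\mathrm{Var}\,Y\le D+O(\mu_0D\log^2D)\le\epsilon^9D^2 .
\]
If $u$ meets $j$ light edges, then $\ex[Y\one_{u\text{ free}}]\le\epsilon^2j$, while $\Pr(u\text{ free})\ge j/D$ by (b). Thus $\ex[Y\mid u\text{ free}]\le\epsilon^2D$. By (c) and Cauchy--Schwarz, $\ex Y\le\epsilon^2D+\epsilon^4D$. Chebyshev's inequality now gives $\Pr(Y>d)\le\epsilon^3$. Hence a light edge retains each of its colors with probability at least $(1-3\epsilon)\epsilon^2$.

\paragraph{The bad events.}
A heavy edge $uv$ is bad if it retains fewer than $\mu_{uv}$ colors. A light edge is bad if it retains fewer than $(1+5\epsilon)\epsilon^2D$ colors. The expected numbers are at least $(1+\epsilon)\mu_{uv}$ and $(1+6\epsilon)\epsilon^2D$, and different colors are independent. So each edge is bad with probability $\exp(-\Omega(\epsilon^{-3/2}))$. By (a), each of these events shares variables with at most $\exp(O(\epsilon^{-1}\log^4D))$ others. Theorem~\ref{thm:MT} therefore finds an outcome with no bad edge.

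\paragraph{The coloring.}
For each heavy pair, greedily give its edges distinct retained colors. Color the light edges from their retained colors by Lemma~\ref{lem:light}. The heavy edges of color $c$ lie on distinct pairs of $M_c$, and the light edges of color $c$ join free vertices. The coloring is therefore proper, which proves the first bound.

\subsection{Proof of Lemma~\ref{lem:matching}}

Take a binary tree with $D$ leaves and height $h=\lceil\log_2D\rceil$. At the leaves place the $D$ color classes, restricted to heavy pairs. Put $\delta=\epsilon/h$ and $t=\lceil6\delta^{-1}\log D\rceil$.

Suppose the children of a node hold $M'$ and $M''$, and the first child has a fraction $\omega$ of the node's leaves. We compute the matching at the node as follows.
\begin{enumerate}
\item Delete each edge of the multigraph $M'\sqcup M''$ independently with probability $\delta$.
\item Independently in each remaining path or cycle, keep the edges of $M'$ with probability $\omega$, and those of $M''$ otherwise. The coin used is attached to the first vertex of the component in a fixed order.
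\item Discard everything in those components that had more than $t$ edges after Step 1.
\end{enumerate}
To obtain $M$, delete each pair of the matching at the root independently with probability $\epsilon$.

The last deletion gives (c). Each node looks to distance $O(t)$, which gives (a). Given $M'$ and $M''$, Step 3 affects a given vertex with probability at most $2(1-\delta)^{t/2}\le D^{-2}$. By induction, $uv$ reaches the root with probability between $(1-\delta)^h\mu_{uv}/D-hD^{-2}$ and $\mu_{uv}/D$. This gives (b).

For (d), let $f(M)$ be the sum of $a_v$ over the covered vertices. Given $M'$ and $M''$, the value of $f$ after Step 2 has mean $(1-\delta)(\omega f(M')+(1-\omega)f(M''))$. Its variance is $O(\|a\|_2^2)$, because each coin in Steps 1 and 2 affects the coverage of at most two vertices, and each vertex is affected by $O(1)$ coins. The change in Step 3 has second moment at most $D^{-2}\|a\|_1^2\le\|a\|_2^2$. So the standard deviation of $f$ grows by $O(\|a\|_2)$ at each level of the tree, and likewise in the last deletion. \qed

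\subsection{Proof of Lemma~\ref{lem:light}}\label{sec:light}

We color in rounds. Let $\ell$ be the current list size. Let $d$ bound the number of lists at a vertex that contain a given color, and let $g=\ell-d$. Initially $d=\lfloor(1-\epsilon)\ell\rfloor$. We maintain $g\ge\epsilon\ell$ and $g^3/\ell^2\ge\epsilon^5D$, so that $\ell\ge\epsilon^5D$. Put $a=\epsilon/\log D$.

While $d>\ell/20$, perform the following round. Each pair $(e,c)$ with $e=uv$ uncolored and $c\in L_e$ is a \emph{trial}, located at $(u,c)$ and $(v,c)$. Add dummy trials, each with one location, so that every location has exactly $d$ trials. Each trial fires independently with probability $\pi=a/d$. An edge $e$ takes a color $c$ if $(e,c)$ fires and no other trial at its two locations does. Color $c$ is removed from all lists at $u$ if any trial at $(u,c)$ fires.

Each of the following statements fails with probability $D^{-\omega(1)}$.
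\begin{enumerate}[(i)]
\item A given list keeps at least $(1-2a-a^2)\ell$ colors. This holds by Hoeffding's bound, since its colors survive independently with probability at least $1-2a$.
\item Fix $(u,c)$. Count the edges $e=uv$ with $c\in L_e$ such that no trial of $e$ fires and no trial at $(v,c)$ fires. The count is at most $d(1-\pi)^{\ell+d-1}+a^2\ell$. Indeed, in (C2) we have $c_i\le2\mu_0$ and $\sum c_i\le d(\ell+d)$, so the failure probability is $\exp(-\Omega(a^3\ell/\mu_0))$.
\item Fix $(u,c)$. Among the trials $(e,c')$ with $u\in e$ and $c\in L_e$, at most $5a^2\ell$ fire together with another trial at one of their locations. The mean is at most $d\ell\pi\cdot2d\pi=2a^2\ell$, and the contributions of different colors $c'$ are independent. Each contribution exceeds $\log D$ with probability at most $a^{\log D}$. Truncate them at $\log D$ and use (C1).
\end{enumerate}
Each statement shares variables with $D^{O(1)}$ others, so Theorem~\ref{thm:MT} makes them all hold.

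An uncolored edge at $u$ that keeps $c$ is counted in (ii) or (iii). After trimming the lists, the new parameters can therefore be taken to be
\[
\ell'=(1-2a)\ell+O(a^2\ell),\qquad d'=d-a(\ell+d)+O(a^2\ell),\qquad g'=(1-a+o(a))g.
\]
Both $g/\ell$ and $g^3/\ell^2$ grow by a factor $1+a+o(a)$. So the invariants persist, and $d\le\ell/20$ after $O(a^{-1}\log D)$ rounds.

Finally, give each remaining edge a random color from its list. The event that two given adjacent edges both take a given color has probability at most $\ell^{-2}$, and it shares variables with at most $4\ell d\le\ell^2/5$ such events. Theorem~\ref{thm:MT} completes the coloring. \qed

\subsection{Proof of the Second Bound}\label{sec:second}

Delete isolated vertices, so that $|V|\le2m$. Let $c_1$ be a large constant.

\begin{lemma}\label{lem:halve}
Let $H\subseteq G$, and let $D\ge\max\{\chi_e^*(H),100c_1^2\log m\}$ be an integer. Put $R=D+\lfloor c_1\sqrt{D\log m}\rfloor$. Given lists of size $\lceil D/2\rceil$, we can in expected polynomial time color part of $H$ so that the rest has fractional chromatic index at most $R-\lceil D/2\rceil$.
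\end{lemma}

\begin{proof}
Process the colors in any order, and let $j_e$ count the colors of $L_e$ processed so far. Put $y_e=1/(R-j_e)$ if $e$ is uncolored, and $y_e=0$ otherwise. If $y$ ever leaves the matching polytope, stop and fail. To process $c$, sample a matching $M$ with marginals $y$, and give color $c$ to those of its edges whose lists contain $c$.

For $c\in L_e$, this changes $y_e$ by $w_e(y_e-\one_{e\in M})$, where $w_e=1/(R-j_e-1)\le2/D$. For $e=uv$ let $B_e=(\one_u+\one_v)(\one_u+\one_v)^{\mathsf T}$. Then $Y=\sum_e(y_e-1/R)B_e$ is a martingale. Its differences are $\ex[Z_c\mid\text{past}]-Z_c$, where
\[
Z_c=\sum_{e\in M,\ c\in L_e}w_eB_e,\qquad 0\preceq Z_c\preceq(4/D)I .
\]
Also $\sum_c\ex[Z_c\mid\text{past}]\preceq D(2/D)^2\sum_eB_e\preceq8I$. Thus (C4) applies with $b,\sigma^2=O(1/D)$. With probability at least $1/2$, we have $\|Y\|\le\eta=O(\sqrt{(\log m)/D})$ throughout, with a constant independent of $c_1$.

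In that case $y$ sums to at most $D/R+\eta$ at each vertex. The sum of $y_e-1/R$ inside a set $S$ equals $\frac12(\one_S^{\mathsf T}Y\one_S-\sum_{v\in S}Y_{vv})\le\eta|S|$. So for odd $|S|\ge3$, the sum of $y$ inside $S$ is at most $(D/R+3\eta)(|S|-1)/2$. Since $D/R+3\eta\le1$ for large $c_1$, the process does not fail. At the end, $y$ lies in the matching polytope and equals $1/(R-\lceil D/2\rceil)$ on all uncolored edges.
\end{proof}

Start with $D_0=\lceil\chi_e^*(G)\rceil$. If $D_0<100c_1^2\log m$, the greedy algorithm suffices. Otherwise iterate the lemma until $D_k<100c_1^2\log m$, and finish greedily. The values $D_j$ are known in advance and satisfy
\[
D_j/2\le D_{j+1}\le D_j/2+c_1\sqrt{D_j\log m}\le0.6D_j .
\]
Phase $j<k$ needs $h_j=\lceil D_j/2\rceil$ colors per list, and the last phase needs $h_k=2D_k$. Assign each color independently to phase $j$ with probability proportional to $t_j=h_j+c_2\sqrt{h_j\log m}$, where $c_2$ is a large constant. By the Chernoff and union bounds, lists of size at least $\sum t_j$ supply every phase with probability at least $1/2$. Finally, summing $D_j/2\le D_j-D_{j+1}+c_1\sqrt{D_j\log m}$ gives $\sum t_j\le D_0+O(\sqrt{D_0\log m})$. This completes the proof of Theorem~\ref{thm:alg}. \qed

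\section{Banded Multigraphs and the Polynomial Method}\label{sec:poly}

In this section we reduce list-edge coloring to a decomposition problem that does not involve the lists. Write $\{x\}$ for the fractional part of $x$.

\begin{definition}
A multigraph is \emph{banded}, with \emph{levels} $H_1,\dots,H_r$, if these are bipartite subgraphs partitioning its edges, and there is $y:V\to[0,1)$ such that
\[
\{y_u+y_v\}<\{y_{u'}+y_{v'}\}\quad\text{whenever } uv\in H_j,\ u'v'\in H_{j'} \text{ and } j<j'.
\]
Its \emph{weight} is $\sum_j\Delta(H_j)$.
\end{definition}

Different levels may have different bipartitions. A bipartite multigraph is banded with one level.

\begin{theorem}\label{thm:banded}
If $G$ is the edge-disjoint union of $k$ banded multigraphs of total weight $w$, then $\chi_e^\ell(G)\le w+O(k)$.
\end{theorem}

Order the edges of a $d$-regular multigraph $H$. A proper coloring $\phi:E(H)\to[d]$ then induces a permutation at each vertex. Let $\sgn\phi$ be the product of the signs of these permutations, and let $\Sigma(H)=\sum_\phi\sgn\phi$.

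\begin{lemma}\label{lem:glynn}
If $p$ is prime and $H$ is a bipartite $(p-1)$-regular multigraph, then $\Sigma(H)\ne0$.
\end{lemma}

\begin{proof}
Let $X$ be an $r\times r$ matrix of indeterminates, and let $L$ be a nonnegative integer matrix with all row and column sums $p-1$. Glynn's theorem~\cite{Glynn} states that the coefficient of $\prod X_{ij}^{L_{ij}}$ in $(\det X)^{p-1}$, multiplied by $\prod L_{ij}!$, is $(-1)^r$ modulo $p$.

Let $L$ be the multiplicity matrix of $H$, whose sides are $A$ and $B$. The integer in Glynn's theorem is then $\sum_\phi\prod_c\sgn\pi_c$, where $\pi_c:A\to B$ is the matching of color $c$. A coloring $\phi$ gives bijections from $E(H)$ to $A\times[p-1]$ and to $B\times[p-1]$. Up to a sign independent of $\phi$, the product of their signs is $\sgn\phi$. The induced map $(u,c)\mapsto(\pi_c(u),c)$ has sign $\prod_c\sgn\pi_c$. Hence $\Sigma(H)\equiv\pm1\pmod p$.
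\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:banded}]
Every large odd integer is a sum of three primes~\cite{Vinogradov}, and $1=2-1$. So every positive integer is a sum of boundedly many numbers of the form $p-1$. Split each level accordingly, using K\H{o}nig's edge coloring theorem, and put its parts in different banded multigraphs with the same $y$. This multiplies $k$ by a constant. We may now assume that each level $H_j$ has $\Delta(H_j)\le d_j$, where $d_j+1$ is prime and $\sum d_j=w$. We show that lists of size $w+2k$ suffice.

\paragraph{Costs.}
Number all the levels consecutively, one banded multigraph after another. If $e=uv$ lies in the $i$-th banded multigraph, whose function is $y^i$, give it the cost
\[
\sigma_e=2i-\lfloor y^i_u+y^i_v\rfloor\in[2k].
\]
We claim that
\begin{equation}\label{eq:unique}
H_j\text{ is the unique cheapest subgraph of }\textstyle\bigcup_{j'\ge j}H_{j'}\text{ with the same degrees as }H_j.
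\end{equation}
Let $H_j$ belong to the $i$-th banded multigraph. Adding $y^i_u+y^i_v$ to the cost of every edge $uv$ does not affect comparisons between subgraphs with the same degrees. The new cost is $2i+\{y^i_u+y^i_v\}$ in the $i$-th banded multigraph, and at least $2i+1$ in the later ones. So each edge of $H_j$ is now strictly cheaper than every edge of a later level, which proves~\eqref{eq:unique}.

\paragraph{A weighted signed count.}
Add a disjoint copy of $G$. For each $j$, join every vertex $v$ to its copy by $d_j-\deg_{H_j}(v)$ edges. Together with the two copies of $H_j$, these edges form a $d_j$-regular bipartite multigraph $\hat H_j$. The union $\hat G$ of the $\hat H_j$ is $w$-regular, with $2n$ vertices, where $n=|V|$.

Split $[w]$ into consecutive intervals $I_j$ of lengths $d_j$. Call a map $\phi:E(\hat G)\to[w]$ \emph{admissible} if it sends $E(\hat H_j)\setminus E(G)$ into $I_j$ for every $j$. Define
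\[
F(\lambda_1,\dots,\lambda_w)=\sum_{\phi\text{ proper, admissible}}\sgn\phi\prod_{e\in E(G)}\lambda_{\phi(e)}^{\sigma_e}.
\]
Substitute $\lambda_c=z_j$ for $c\in I_j$, and consider the coefficient of $\prod_jz_j^{\sigma(H_j)}$. For a proper admissible $\phi$, the edges of $G$ with colors in $I_j$ have the same degrees as $H_j$. By~\eqref{eq:unique} and induction on $j$, the coloring contributes only if $\phi^{-1}(I_j)=\hat H_j$ for all $j$. For such colorings, the inversions between different levels do not depend on $\phi$. The coefficient is therefore $\pm\prod_j\Sigma(\hat H_j)$, which is nonzero by Lemma~\ref{lem:glynn}. So $F$ is a nonzero polynomial, and we may fix distinct reals $\lambda_c$ with $F(\lambda)\ne0$.

\paragraph{Extracting a monomial.}
Let $\mathcal P(x)=\prod_{v\in V(\hat G)}\prod_{e<f,\ e,f\ni v}(x_f-x_e)$ and $\beta_c=\prod_{c'\ne c}(\lambda_c-\lambda_{c'})^{-1}$. Since $\mathcal P$ vanishes on improper colorings,
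\[
\sum_{\phi\text{ admissible}}\mathcal P\bigl((\lambda_{\phi(e)})_e\bigr)\prod_{e\in E(\hat G)}\beta_{\phi(e)}\prod_{e\in E(G)}\lambda_{\phi(e)}^{\sigma_e}
=F(\lambda)\prod_{c<c'}(\lambda_{c'}-\lambda_c)^{2n}\prod_c\beta_c^{\,n}\ne0 .
\]
The contribution of a monomial $\prod x_e^{t_e}$ of $\mathcal P$ to the left side factors over the edges. The factor of $e\in E(G)$ is $\sum_c\beta_c\lambda_c^{t_e+\sigma_e}$, which by Lagrange interpolation vanishes when $t_e+\sigma_e\le w-2$. Hence some monomial of $\mathcal P$ has $t_e\ge w-1-2k$ for all $e\in E(G)$.

Now $\mathcal P(x)=\pm\mathcal P(1/x)\prod_ex_e^{2(w-1)}$. So some monomial of $\mathcal P$ has $t_e\le w-1+2k$ for all $e\in E(G)$. As $\mathcal P$ is homogeneous, the Combinatorial Nullstellensatz~\cite{Alon} shows that it is nonzero somewhere on any product of sets $L_e\subset\mathbb{R}$ with $|L_e|>t_e$. Giving very long lists to the edges outside $G$ finishes the proof.
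\end{proof}

\section{A List Version of Vizing's Theorem: Proof of Theorem~\ref{thm:main}}\label{sec:main}

The theorem follows from Theorem~\ref{thm:banded} and the next lemma.

\begin{lemma}\label{lem:band}
For every $\eta>0$ there are integers $C,D_0$ with the following property. Let $D\ge D_0$ and $1\le\mu\le D^{1-\eta}$ be integers, and let $K$ be the largest multiple of $4$ not exceeding $(D/\mu)^{1/200}$. Let $G$ have maximum degree at most $D$ and multiplicity at most $\mu$, and let $R\subseteq G$ have $\Delta(R)\le\mu\sqrt K$.

Then there are an integer $d$ with $(1-3/K)D\le Kd\le D$, and four edge-disjoint banded subgraphs of $G$ with $K$ levels in all, each level of maximum degree at most $d$, such that the remaining multigraph $G'$ satisfies
\[
\Delta(G')\le D-Kd+C\mu\qquad\text{and}\qquad\Delta(G'\cap R)\le C\mu .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
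If $\Delta$ is bounded, color greedily. If $\mu\ge\Delta^{12/13}$, use Theorem~\ref{thm:alg} and $\chi_e^*\le\Delta+\mu$. So assume that $\Delta$ is large and $x=\Delta/\mu\ge\Delta^{1/13}$. Take $\eta=1/13000$.

Put $D_1=\Delta$. While $D_i>\mu x^{1/1000}$, apply Lemma~\ref{lem:band} to the remaining multigraph with $D=D_i$ and $R=\emptyset$, and put
\[
D_{i+1}=D_i-K_id_i+C\mu\le4D_i/K_i .
\]
Since $K_i\ge x^{\Omega(1)}$, this stops after $O(1)$ steps. It leaves a multigraph $R$ with $\Delta(R)\le D_r\le\mu x^{1/1000}$.

Now take back one level $B$ produced in the first step. We have $\Delta(B)\le d_1$ and $d_1\ge\mu x^{0.99}$. Apply the lemma to $B\cup R$ and its subgraph $R$, with $D=d_1+D_r$. This is allowed because $K\ge x^{1/500}$. What remains of $B$ is bipartite, with maximum degree at most $d_1+D_r-Kd+C\mu$. What remains of $R$ is a union of $O(\mu)$ matchings. We have split $G$ into $O(\mu)$ banded multigraphs of total weight at most
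\[
\Bigl(\sum_{i<r}K_id_i-d_1\Bigr)+Kd+(d_1+D_r-Kd)+O(\mu)=\Delta+O(\mu).
\]
Theorem~\ref{thm:banded} completes the proof.
\end{proof}

The rest of the paper proves Lemma~\ref{lem:band}. Implied constants may depend on $\eta$, and $D$ is large. We may assume that $G$ is $D$-regular: repeatedly take two copies and join each vertex of degree less than $D$ to its copy by one edge. The conclusion of the lemma passes to subgraphs.

Let $P$ be the adjacency matrix of $G$ divided by $D$. It is symmetric and stochastic, with zero diagonal. Its nonzero entries lie between $1/D$ and
\[
\theta=\mu/D\le K^{-200}.
\]

\subsection{The Template}

The levels will be modeled on bipartite graphs on a set of labels. Put $N=8K^2$ and $\gamma=(K-2)/K^2$.

\begin{lemma}\label{lem:template}
There are a set $\Omega$ of $N$ labels and edge-disjoint, connected, bipartite, $\gamma N$-regular simple graphs $\Gamma_1,\dots,\Gamma_K$ on $\Omega$, which form the levels of four banded graphs. Moreover, there are disjoint pairs $\Omega_1,\dots,\Omega_K\subset\Omega$ such that the two labels of $\Omega_\ell$ lie on opposite sides of $\Gamma_\ell$ and on the same side of every other $\Gamma_{\ell'}$.
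\end{lemma}

\begin{proof}
For $0\le j<K/2$, define a multigraph $\Lambda_j$ on $\mathbb{Z}_K$ whose sides consist of the elements $\alpha_r=j+r$ and $\beta_r=j+1-r$, for $1\le r\le K/2$. Join $\alpha_r$ to $\beta_r$ by two edges, or by three if $r\in\{1,K/2\}$. Join $\alpha_r$ to $\beta_{r'}$ by one edge if $|r-r'|=1$. Then $\Lambda_j$ is connected and $4$-regular, and the ends of each edge sum to $2j$, $2j+1$ or $2j+2$. Summed over $j$, a pair has multiplicity $3$ if its difference is $\pm1$, and at most $2$ otherwise.

For $i\in\{1,2\}$, define $\Lambda_{i,j}$ on $\mathbb{Z}_K^2$ as follows. Two points are joined as their $i$-th coordinates are in $\Lambda_j$, unless their other coordinates differ by $\pm1$, in which case they are not joined. This multigraph is bipartite and $4(K-2)$-regular. It is connected, because the relation ``not differing by $\pm1$'' is reflexive and connected. Summed over $i$ and $j$, every pair has multiplicity at most $4$.

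Let $\Omega=\mathbb{Z}_K^2\times[8]$. Since $K_{8,8}$ splits into four Hamilton cycles, we can replace each edge of each $\Lambda_{i,j}$ by its own Hamilton cycle between the corresponding sets of eight labels. This gives $K$ edge-disjoint, connected, bipartite graphs $\Gamma_{i,j}$ of degree $8(K-2)=\gamma N$.

Fix $i$ and $\pi\in\{0,1\}$, and put $y_b=\{(b_i-\pi)/K\}$ for $b\in\Omega$. If $j\equiv\pi\pmod2$, every edge $bc$ of $\Gamma_{i,j}$ has $K\{y_b+y_c\}\in2(j-\pi)+\{0,1,2\}$. So these graphs are the levels of a banded graph.

Finally, consider two labels that have $i$-th coordinates $j$ and $j+1$ and otherwise agree. They are on opposite sides in $\Gamma_{i,j}$ only. Each $(i,j)$ has $8K$ disjoint pairs of this kind, so the $\Omega_\ell$ can be chosen greedily.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:band}}

Fix $\Gamma\in\{\Gamma_1,\dots,\Gamma_K\}$, and let $\tau:\Omega\to\{\pm1\}$ indicate its sides. Given a labeling $a':V\to\Omega$, write $\tau_u=\tau(a'_u)$, and write $u\sim v$ if $a'_ua'_v\in\Gamma$. Define
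\[
\xi_u=\tau_u\Bigl(\gamma^{-1}\sum_{v\sim u}P_{uv}-1\Bigr),\qquad
\partial_\Gamma S=\sum_{u\in S,\ v\notin S,\ u\sim v}P_{uv}.
\]
Thus $\xi_u$ is the signed relative error in the degree of $u$ in the subgraph formed by the edges with $u\sim v$. The next lemma allows us to correct these errors by a small flow.

\begin{lemma}\label{lem:cut}
There is a labeling $a':V\to\Omega$ such that:
\begin{enumerate}[(a)]
\item each vertex meets $O(\mu)$ edges $uv$ of $R$ with $a'_ua'_v\notin\bigcup_\ell\Gamma_\ell$;
\item $|\xi(S)|\le K^{-2}\partial_\Gamma S+O(\theta|S|)$ for every $\Gamma$ and every $S\subseteq V$.
\end{enumerate}
\end{lemma}

We assume Lemma~\ref{lem:cut} for now. Let $G_\ell$ consist of the edges $uv$ with $a'_ua'_v\in\Gamma_\ell$. By Lemma~\ref{lem:template}, any subgraphs of the $G_\ell$ form the levels of four banded multigraphs.

\paragraph{A fractional solution.}
Fix $\ell$. Lemma~\ref{lem:flow} gives a flow $\psi$, supported on $G_\ell$, with $|\psi_{uv}|\le K^{-2}P_{uv}$ and $\|\dv\psi-\xi\|_\infty=O(\theta)$. Give each edge $uv$ of $G_\ell$ the weight $1-\gamma\tau_u\psi_{uv}/P_{uv}$, which is symmetric in $u$ and $v$. The weighted degree of $u$ is
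\[
\gamma D\bigl(1+\tau_u(\xi_u-\dv\psi(u))\bigr)=\gamma D\pm C_1\mu/K
\]
for some constant $C_1$.

Let $d=\lfloor(1-2K^{-2})\gamma D\rfloor$, so that $(1-3/K)D\le Kd\le D$. Multiply all weights by $(d-(C_1+1)\mu/K)/(\gamma D)$, which puts them in $[1-4K^{-2},1]$. Then raise the weights on $R\cap G_\ell$ to $1$. This adds at most $4K^{-2}\mu\sqrt K\le\mu/K$ to any degree. The weighted degree of $v$ in $G_\ell$ is now $d-\delta_{v,\ell}$, where the \emph{deficiencies} satisfy $\delta_{v,\ell}\ge0$ and $\sum_\ell\delta_{v,\ell}=O(\mu)$.

\paragraph{Rounding.}
Call $(v,\ell)$ \emph{open} if $\delta_{v,\ell}\notin\mathbb{Z}$. Consider a component of the edges of $G_\ell$ with non-integral weight. The sum of $\tau_v\delta_{v,\ell}$ over its vertices is an integer, so if it contains an open pair then it contains $j\ge2$ of them. The component is connected and bipartite. Hence perturbing its weights can realize any small change of these $j$ deficiencies that preserves their signed sum, while fixing its other deficiencies.

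If there are $J>0$ open pairs in all, we thus have at least $J/2$ degrees of freedom. At most $J/3$ vertices lie in three or more open pairs. So we can move the weights, keeping $\sum_\ell\delta_{v,\ell}$ fixed at those vertices, until one more weight or deficiency becomes an integer.

Repeat this until no pair is open. Each deficiency stays between its original floor and ceiling, and each sum $\sum_\ell\delta_{v,\ell}$ grows by at most $2$. By the integrality of bipartite flows, $G_\ell$ has a subgraph with degrees $d-\delta_{v,\ell}$ that contains all edges of weight $1$. Together these subgraphs use $Kd-O(\mu)$ edges at each vertex. By Lemma~\ref{lem:cut}(a), they miss only $O(\mu)$ edges of $R$ there. \qed

\medskip
It remains to prove Lemma~\ref{lem:cut}. We choose a random labeling and then adjust it on a sparse set.

\subsection{The Initial Labeling}

There are too many sets $S$ for a union bound, so we approximate them by sets with short descriptions, in the spirit of~\cite{FK}. A \emph{description} of $T\subseteq V$ is a multiset of terms $(x_i,\sigma_i)\in V\times\{\pm1\}$ such that
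\[
T=\Bigl\{v:\sum_i\sigma_iP^2(x_i,v)>4\theta\Bigr\}.
\]

\begin{lemma}\label{lem:describe}
For every $h\in\mathbb{R}^V$ there is a set $T(h)$, described by at most $64\theta\|h\|_2^2$ terms, with $\{Ph>5/8\}\subseteq T(h)\subseteq\{Ph>3/8\}$.
\end{lemma}

\begin{proof}
Start with $g=0$. While $\sigma P(h-g)(x)>1/8$ for some vertex $x$ and sign $\sigma$, add $\sigma P(x,\cdot)/(8\theta)$ to $g$. Since $\|P(x,\cdot)\|_2^2\le\theta$, each step decreases $\|h-g\|_2^2$ by at least $1/(64\theta)$. At the end, let $T(h)=\{Pg>1/2\}$.
\end{proof}

For a pair $f=(f^+,f^-)$ of functions on $V$, define
\[
\nabla_{uv}=P_{uv}\bigl(f^+(u)-f^-(v)\bigr),\qquad
\cD(f)=\sum_{u,v}|\nabla_{uv}|,\qquad
\nu_z=\sum_v\bigl(|\nabla_{zv}|+|\nabla_{vz}|\bigr),
\]
where sums over $u,v$ run over ordered pairs. Let $\|f\|_1=\|f^+\|_1+\|f^-\|_1$. An \emph{$s$-pair} is a pair $f=(\one_T,\one_Z)$ such that $T$ and $Z$ are described by $s$ terms in total. For an $s$-pair we have $\nu_z\le2$ and $\sum_z\nu_z=2\cD(f)$.

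For each $\Gamma$, with sides $\tau$, and each labeling $a$, put
\[
k(b,c)=\gamma^{-1}\one[\tau(b)=1,\ bc\in\Gamma]-\tfrac12\bigl(1+\tau(b)-\tau(c)\bigr),\qquad
Q_a(f)=\sum_{u,v}\nabla_{uv}\,k(a_u,a_v).
\]
Note that $|k|\le2K$, and that $k$ averages to zero in either argument when the other is fixed.

The following lemma is proved in Appendix~\ref{app}. Put $\rho=K^{-90}$.

\begin{lemma}\label{lem:random}
There are a set $U\subseteq V$ and a labeling $a:V\to\Omega$, with classes $V_b=a^{-1}(b)$, such that the following hold for all vertices $x$, labels $b,c$ and $s$-pairs $f$.
\begin{enumerate}[(P1)]
\item $|P\one_{V_b}(x)-1/N|\le K^{-99}$ and $|P\one_{V_b\cap U}(x)-\rho/N|\le K^{-99}$. In particular, $P\one_U\le2\rho$.
\item Only $O(\mu)$ edges $xv$ of $R$ have $v\in U$ or $ba_v\notin\bigcup_\ell\Gamma_\ell$.
\item $\sum_{z\in U}\nu_z=O(\rho\cD(f)+Ks)$.
\item $\cD(f)\le4N^2\bigl(\sum_{u\in V_b\setminus U,\ v\in V_c\setminus U}|\nabla_{uv}|+K^6s\bigr)$.
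\item For every $\Gamma$ and every labeling $a'$ that agrees with $a$ outside $U$,
\[
|Q_{a'}(f)|=O\bigl(K^{-40}(\cD(f)+s)+\theta\|f\|_1\bigr).
\]
\end{enumerate}
\end{lemma}

\subsection{The Local Search}

\begin{lemma}\label{lem:search}
There is a labeling $a'$, agreeing with $a$ outside $U$, with the following property. For every $\Gamma$ there is a flow $\phi$ such that $|\phi_{uv}|\le K^{-40}P_{uv}$ and $\|P\tau-\dv\phi\|_\infty\le4\theta$, where $\tau_u=\tau(a'_u)$.
\end{lemma}

\begin{proof}
Let $U_\ell=U\cap a^{-1}(\Omega_\ell)$, and allow each vertex of $U_\ell$ to take either label of $\Omega_\ell$. The sets $U_\ell$ are disjoint, and the choices on $U_\ell$ affect the sides of $\Gamma_\ell$ only. So we may treat each $\ell$ separately.

Choose the signs $\tau_z$ for $z\in U_\ell$, and a flow with $|\phi_{uv}|\le K^{-40}P_{uv}$, to minimize
\[
\Psi=\sum_v\cosh(r_v/\theta),\qquad\text{where } r=P\tau-\dv\phi .
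\]
Suppose that $\|r\|_\infty=\lambda\theta$ with $\lambda>4$. By symmetry, assume that $S=\{v:r_v=\lambda\theta\}$ is nonempty. Write $\partial S=\sum_{u\in S,v\notin S}P_{uv}$ and $q=P\one_S$.

For $u\in S$ and $v\notin S$ we have $\phi_{uv}=K^{-40}P_{uv}$, since otherwise increasing $\phi_{uv}$ would decrease $\Psi$. Therefore
\begin{equation}\label{eq:saturated}
\langle P\tau,\one_S\rangle>K^{-40}\partial S .
\end{equation}

Next, every $z\in U_\ell$ with $q_z\ge0.99$ has $\tau_z=-1$. Otherwise, flipping $\tau_z$ would lower each $r_v$ by $2P_{zv}\le2\theta$, and would change $\Psi$ by at most
\[
\frac2\theta\bigl(-0.99\sinh(\lambda-2)+0.01\sinh(\lambda+2)\bigr)<0 .
\]
It follows that $\tau_zq_z\le-q_z+200q_z(1-q_z)$ for all $z\in U_\ell$. By (P1), we have $\|P(\tau\one_{V\setminus U_\ell})\|_\infty=O(K^{-97})$ and $P\one_{U_\ell}\ge\rho/N=K^{-92}/8$. Hence
\begin{equation}\label{eq:upper}
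\langle P\tau,\one_S\rangle\le\bigl(O(K^{-97})-K^{-92}/8\bigr)|S|+200\sum_{z\in U}q_z(1-q_z).
\end{equation}

To bound the last sum, let $T=T(\one_S)$ and $f=(\one_T,\one_T)$. This is an $s$-pair with $s\le128\theta|S|$. Every vertex of $S\triangle T$ sends $P$-weight at least $3/8$ across the cut defined by $S$. So $|S\triangle T|\le6\,\partial S$ and $\cD(f)=2\,\partial T\le14\,\partial S$. Also $q_z(1-q_z)\le\nu_z+P\one_{S\triangle T}(z)$. By (P3) and $P\one_U\le2\rho$, the last sum in~\eqref{eq:upper} is $O(\rho\,\partial S+K\theta|S|)$. Thus $\langle P\tau,\one_S\rangle\le O(\rho)\,\partial S$, contradicting~\eqref{eq:saturated}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cut}}

Take $a'$ from Lemma~\ref{lem:search}, with classes $V'_b$. Part (a) follows from (P2). By (P1), $|P\one_{V'_b}-1/N|\le3\rho$ everywhere, and so $\|\xi\|_\infty\le3N\rho=O(K^{-88})$. For part (b), fix $\Gamma$ and $S$, and put $\cE=\partial_\Gamma S+\theta|S|$.

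\paragraph{Approximating $S$.}
For each label $b$ let $T_b=T(N\one_{S\cap V'_b})$. For an edge $bc$ of $\Gamma$, let $f_{bc}=(\one_{T_c},\one_{T_b})$. This is an $s$-pair with $s\le128N^2\theta|S|=O(K^4\cE)$.

Let $u\in V'_b$. If $u\in T_c\setminus S$, then $P\one_{S\cap V'_c}(u)>3/(8N)$. If $u\in S\setminus T_c$, then $P\one_{V'_c\setminus S}(u)\ge3/(8N)-3\rho$. In both cases $u$ contributes at least $1/(4N)$ to $\partial_\Gamma S$, so
\begin{equation}\label{eq:approx}
|V'_b\cap(S\triangle T_c)|\le4N\,\partial_\Gamma S .
\end{equation}
The same holds with $b$ and $c$ exchanged. Therefore $f_{bc}$ satisfies $\sum_{u\in V'_b,v\in V'_c}|\nabla_{uv}|\le(1+8N)\partial_\Gamma S$, and (P4) gives $\cD(f_{bc})=O(K^{14}\cE)$.

If $c$ and $c'$ are both adjacent to $b$, then $|T_c\triangle T_{c'}|\le\cD(f_{bc})+\cD(f_{bc'})$, because $P$ is stochastic. Since $\Gamma$ is connected, any two labels $c,c'$ on the same side satisfy $|T_c\triangle T_{c'}|=O(K^{16}\cE)$.

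As $\Gamma$ is regular, it has an edge $bc$ with $\tau(b)=1$ and $|S\cap V'_b|+|S\cap V'_c|\le2|S|/N$. Let $f=f_{bc}$. Then $\|f\|_1\le6|S|$ by Lemma~\ref{lem:describe} and Markov's inequality. Put
\[
S'=\{u\in T_c:\tau_u=1\}\cup\{u\in T_b:\tau_u=-1\}.
\]
Combining~\eqref{eq:approx} with the previous paragraph, for each of the $N$ labels, gives $|S\triangle S'|=O(K^{18}\cE)$. Hence $|\xi(S)-\xi(S')|=O(K^{-70}\cE)$.

\paragraph{Evaluating $\xi(S')$.}
Let $g=f^++f^-$. By the definitions of $\xi$ and $k$,
\[
\xi(S')=Q_{a'}(f)+\frac12\sum_{u,v}\nabla_{uv}(1+\tau_u-\tau_v)-\sum_{u\in S'}\tau_u .
\]
Since $P$ is symmetric and stochastic,
\[
\sum_{u,v}\nabla_{uv}(1+\tau_u-\tau_v)=|T_c|-|T_b|+\langle\tau,g\rangle-\langle P\tau,g\rangle .
\]
Also $2\sum_{u\in S'}\tau_u=|T_c|-|T_b|+\langle\tau,g\rangle$. Thus
\[
\xi(S')=Q_{a'}(f)-\tfrac12\langle P\tau,g\rangle .
\]
We have $\sum_{u,v}P_{uv}|g(u)-g(v)|\le2\cD(f)$, so Lemma~\ref{lem:search} gives $|\langle P\tau,g\rangle|\le K^{-40}\cD(f)+4\theta\|f\|_1$. Together with (P5), this yields $|\xi(S)|=O(K^{-26}\cE+\theta|S|)$, which proves (b). \qed

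\appendix

\section{Proof of Lemma~\ref{lem:random}}\label{app}

We apply Lemma~\ref{lem:LLL} twice, first to choose $U$ and then to choose $a$.

\paragraph{The events.}
Link two terms in the description of an $s$-pair if their vertices are at distance at most $6$ in $G$. The matrix $\nabla$ is the sum of the matrices defined by the components of the description. Each of these is supported within distance $3$ of its component, so they involve disjoint sets of vertices. Consequently both sides of (P4), and of~\eqref{eq:U} and~\eqref{eq:Phi} below, are additive over components. It suffices to enforce these inequalities for connected descriptions with $s\ge1$ terms. Such a condition is given size $s$. It depends only on the vertices within distance $3$ of the description. By traversing a spanning tree, we see that a vertex is within distance $3$ of at most $D^{O(s)}$ connected descriptions with $s$ terms.

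All our other conditions have size $1$. Each involves $D^{O(1)}$ variables, and each variable is involved in $D^{O(1)}$ of them. So Lemma~\ref{lem:LLL} applies with an absolute constant $c$. Since $K\ge D^{\eta/201}$, a failure probability of $\mathrm{e}^{-Ks}$ is small enough. For size $1$, so is $K^{-C/2}$ when $C=C(\eta)$ is large.

\paragraph{Choosing $U$.}
Put each vertex in $U$ independently with probability $\rho$. We impose three conditions. The first is $|P\one_U(x)-\rho|\le K^{-99}$. By Hoeffding's bound it fails with probability at most $2\exp(-2K^{-198}/\theta)\le \mathrm{e}^{-K}$. The second is that at most $C\mu$ edges of $R$ join $x$ to $U$. The mean is at most $\mu/\sqrt K$, so by (C1) this fails with probability at most $K^{-C/2}$. The third is
\begin{equation}\label{eq:U}
\sum_{z\in U}\min(\nu_z,\beta)\le4\rho\cD(f)+\beta Ks\qquad\text{for }\beta\in\{\rho,2\}.
\end{equation}
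For each $\beta$, this fails with probability at most $\mathrm{e}^{-Ks}$ by (C1). Fix a set $U$ satisfying all these conditions. The case $\beta=2$ gives (P3).

\paragraph{Properties (P1), (P2) and (P4).}
Now choose the labels independently and uniformly. The failure probabilities for (P1) and (P2) are bounded as above, using $\Pr(ba_v\notin\bigcup_\ell\Gamma_\ell)=1-K\gamma=2/K$.

For (P4), note that $\sum_{z\in U}\nu_z\le4\rho\cD(f)+2Ks$ by~\eqref{eq:U}. So the sum in (P4) has mean at least $(\cD(f)/2-2Ks)/N^2$. If (P4) fails, the sum falls short of its mean by at least $\cD(f)/(4N^2)+K^6s/2$. The label of $z$ changes the sum by at most $\nu_z$, and $\sum\nu_z^2\le4\cD(f)$. By (C2), the failure probability is at most $2\exp(-K^6s/(4N^2))\le \mathrm{e}^{-Ks}$.

\paragraph{Property (P5) for $a'=a$.}
Regard pairs $f$ as vectors on $V\times\{+,-\}$. Put
\[
\tilde P=\begin{pmatrix}0&P\\P&0\end{pmatrix},\qquad t=K^6,\qquad \Pi=\tilde P\Bigl(\frac{I+\tilde P}2\Bigr)^t .
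\]
We first replace $\Pi$ by a sparse matrix. The entry $\Pi(x,w)$ is the total probability of the walks $x=x_0,x_1,\dots,x_{t+1}=w$ with one ordinary step and $t$ lazy steps. Consider the sums of these probabilities over the walks with a given start, with a given end, with both given, and with a given $i$-th step $(x_{i-1},x_i)$. Each walk lies in $t+4\le D$ of these sums. By Theorem~\ref{thm:BF}, we can round the probabilities to multiples of $D^{-10}$ while changing each sum by at most $D^{-9}$.

Let $\Pi'$ be the resulting matrix. Its rows and columns have sums $1\pm D^{-9}$, and so have at most $2D^{10}$ nonzero entries. For $x\ne x'$, the walks with $i$-th step $(x,x')$ now have total weight at most $2\tilde P(x,x')$. Hence every $f$ satisfies
\begin{equation}\label{eq:smooth}
\|f-\Pi'f\|_1\le4(t+1)\cD(f)+D^{-9}\|f\|_1 .
\end{equation}

Every pair $g$ satisfies $\sum\nabla_{uv}(g)^2\le\theta\langle g,(I-\tilde P)g\rangle$. For a column $g$ of $\Pi$, this is at most $\theta^2/t$. Indeed, the columns of $\tilde P$ have squared norm at most $\theta$, and $(1-z)((1+z)/2)^{2t}\le1/t$ on $[-1,1]$. The column $g_w=\Pi'(\cdot,w)$ is within squared Euclidean distance $3D^{-9}$ of $\Pi(\cdot,w)$. Therefore $\sum\nabla_{uv}(g_w)^2=O(\theta^2/t)$.

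Order the vertices, and group the terms of $Q_a(g_w)$ by their later vertex. Since $k$ averages to zero in each argument, the groups are martingale differences. Given the label of that later vertex, each group is itself a sum of independent centered terms. Two applications of (C3) give $\|Q_a(g_w)\|_p=O(pK\theta/\sqrt t)$. Taking $p=K$, we get $\Pr(|Q_a(g_w)|>\theta)\le \mathrm{e}^{-K}$. We add the conditions $|Q_a(g_w)|\le\theta$, for all $w$ and $\Gamma$, to our list.

Suppose that these conditions and (P1) hold. We can write $Q_a(f)=\langle\zeta,f\rangle$, where $\|\zeta\|_\infty\le N\cdot2K\cdot K^{-99}=O(K^{-96})$. Since $\Pi'f=\sum_wf(w)g_w$, inequality~\eqref{eq:smooth} gives, for every $f$,
\begin{equation}\label{eq:Q}
|Q_a(f)|\le\|\zeta\|_\infty\|f-\Pi'f\|_1+\theta\|f\|_1=O\bigl(K^{-90}\cD(f)+\theta\|f\|_1\bigr).
\end{equation}

\paragraph{Changing labels on $U$.}
Our last condition is that, for every $\Gamma$ and every $s$-pair,
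\begin{equation}\label{eq:Phi}
\Phi:=\sum_{z\in U}\sum_{b\in\Omega}\Bigl(\Bigl|\sum_v\nabla_{zv}k(b,a_v)\Bigr|+\Bigl|\sum_u\nabla_{uz}k(a_u,b)\Bigr|\Bigr)\le K^{-40}(\cD(f)+s).
\end{equation}
Each inner sum has mean zero, absolute value at most $2K\nu_z$, and standard deviation at most $2K\sqrt\theta\le2K\rho$. By~\eqref{eq:U} with $\beta=\rho$, we get $\ex\Phi=O(K^4\rho(\cD(f)+s))$. Since $P\one_U\le2\rho$, the label of $v$ changes $\Phi$ by $O(K^3\min(\nu_v,\rho))$. The squares of these bounds sum to $O(K^{-84}\cD(f))$. By (C2), condition~\eqref{eq:Phi} fails with probability $\exp(-\Omega(K^4s))$.

Lemma~\ref{lem:LLL} now gives a labeling $a$ that satisfies all our conditions. Let $a'$ agree with $a$ outside $U$. Then
\[
k(a'_u,a'_v)-k(a_u,a_v)=\bigl[k(a'_u,a_v)-k(a_u,a_v)\bigr]+\bigl[k(a_u,a'_v)-k(a_u,a_v)\bigr]+O(K)\one[u,v\in U].
\]
Multiply by $\nabla_{uv}$ and sum. By~\eqref{eq:U} and~\eqref{eq:Phi},
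\[
|Q_{a'}(f)-Q_a(f)|\le2\Phi+O(K)\sum_{z\in U}\min(\nu_z,2\rho)=O\bigl(K^{-40}(\cD(f)+s)\bigr).
\]
Together with~\eqref{eq:Q}, this proves (P5). \qed

\end{document}
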